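\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{On the enstrophy-constrained optimal mixing problem for arbitrary initial configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
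\maketitle

\begin{abstract}
Incompressible velocity fields with $\norm{\nabla v}_{L^p}\leq 1$, $p>1$, mix a passive scalar at most exponentially fast. For $1<p\leq d$ we determine the best possible exponential rate for every mean-free initial datum in $L^2(\T^d)$, up to a factor depending only on $d$ and $p$. This covers the enstrophy constraint in all dimensions $d\geq2$. The rate is given by an explicit functional of the distribution of the datum, which involves the $p$-capacity of small balls. For a dye of small volume fraction $a$ and $p=2$, the optimal rate is of order $\sqrt{\log(1/a)}$ in two dimensions and $a^{-1/6}$ in three. The estimate of Iyer, Kiselev and Xu allows $a^{-1/2}$, while smooth time-periodic fields only achieve rates bounded independently of $a$. The proof combines a capacitary inequality for difference quotients of Sobolev functions with a smooth flow that repeatedly splits and moves droplets.
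\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$, $d\geq 2$, and fix an exponent $1<p\leq d$. We study solutions of
\begin{equation}\label{eq:transport}
\partial_t\rho+v\cdot\nabla\rho=0,\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
where $v\in C^\infty([0,\infty)\times\T^d;\R^d)$ is divergence-free and
\begin{equation}\label{eq:data}
\rho_0\in L^2(\T^d),\qquad \int_{\T^d}\rho_0\,dx=0,\qquad \rho_0\neq0.
\end{equation}
We call $v$ \emph{admissible} if
\begin{equation}\label{eq:constraint}
\norm{\nabla v(t,\cdot)}_{L^p(\T^d)}\leq1\quad\text{for all }t\geq0.
\end{equation}
For $p=2$ this is the enstrophy constraint, or fixed power constraint, of Lin, Thiffeault and Doering \cite{LTD}. As in their work, mixing is measured by the homogeneous norm
\[
\norm{\rho}_{H^{-1}}=\sup\Big\{\int_{\T^d}\rho\varphi\,dx:\norm{\nabla\varphi}_{L^2}\leq1\Big\}.
\]

Under an energy constraint this norm can vanish in finite time, and one asks for the shortest such time, see Gebhard \cite{Gebhard}. Under \eqref{eq:constraint} it decays at most exponentially, and the corresponding quantity is a rate.

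\begin{definition}
The optimal mixing rate of $\rho_0$ is
\[
\gamma_p(\rho_0):=\sup_{v\text{ admissible}}\ \limsup_{t\to\infty}\frac1t\log\frac{1}{\norm{\rho(t,\cdot)}_{H^{-1}}}.
\]
\end{definition}

Throughout, $C$ denotes positive constants that depend only on $d$ and $p$, and $A\asymp B$ means $C^{-1}B\leq A\leq CB$.

\subsection{Lower bounds}

Iyer, Kiselev and Xu \cite{IKX} proved an exponential lower bound on the mixing norm of bounded data. For fixed $\lambda\in(0,1)$ it gives
\begin{equation}\label{eq:IKX}
\gamma_p(\rho_0)\leq C_\lambda\abs{\{\rho_0>\lambda\norm{\rho_0}_{L^\infty}\}}^{-1/p}.
\end{equation}
They left open whether this dependence on the datum is optimal. They also asked whether the decay must eventually slow down to a rate determined by the domain alone.

To describe the correct dependence, set $k(0)=0$ and, for $a\in(0,1]$,
\begin{equation}\label{eq:k}
k(a):=\begin{cases}a^{1-p/d},&p<d,\\ \big(d+\log(1/a)\big)^{1-d},&p=d.\end{cases}
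\end{equation}
This function is continuous, increasing, concave and at most $1$. For small $a$ it is comparable to the $p$-capacity of a ball of volume $a$ inside the unit ball.

A unit of mass at concentration $s$ occupies the volume $1/s$. Suppose it is neutralized by a unit of negative mass at concentration $\sigma$. Then the smaller of the two volumes is the fraction $\min\{s,\sigma\}/(s+\sigma)$ of their sum. We give such a pair the weight
\begin{equation}\label{eq:c}
c(s,\sigma):=\Big(\frac1s+\frac1\sigma\Big)\,k\Big(\frac{\min\{s,\sigma\}}{s+\sigma}\Big),\qquad s,\sigma>0.
\end{equation}
Let $\rho_0^\pm\geq0$ be the positive and negative parts of $\rho_0$. Define measures on $(0,\infty)$ by
\[
\mu_\pm(I):=\int_{\{\rho_0^\pm\in I\}}\rho_0^\pm\,dx.
\]
Both have total mass $M:=\frac12\norm{\rho_0}_{L^1}$. Let $q_\pm:(0,M)\to(0,\infty)$ be non-decreasing functions that push Lebesgue measure forward to $\mu_\pm$.

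\begin{definition}
The mixing capacity of $\rho_0$ is
\begin{equation}\label{eq:K}
\cK(\rho_0):=\int_0^M c\big(q_+(m),q_-(M-m)\big)\,dm.
\end{equation}
\end{definition}

In \eqref{eq:K} the highest concentrations of one sign are paired with the lowest concentrations of the other. Note that $0<\cK(\rho_0)\leq\abs{\{\rho_0\neq0\}}\leq1$.

\begin{theorem}\label{thm:lower}
For every $\rho_0$ as in \eqref{eq:data} there is $r_0>0$ such that for every smooth divergence-free $v$ and every $T\geq0$
\[
\norm{\rho(T,\cdot)}_{H^{-1}}\geq r_0^2\exp\Big(-C\,\cK(\rho_0)^{-1/p}\int_0^T\norm{\nabla v(t,\cdot)}_{L^p}\,dt\Big).
\]
\end{theorem}

Concavity gives $k(a)\geq k(1)a$, and therefore $\cK(\rho_0)\geq k(1)M/\norm{\rho_0}_{L^\infty}$. Thus Theorem \ref{thm:lower} contains \eqref{eq:IKX}.

\subsection{Sharpness}

The rate in Theorem \ref{thm:lower} is attained, up to a constant factor, for each individual datum.

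\begin{theorem}\label{thm:sharp}
For every $\rho_0$ as in \eqref{eq:data} there are an admissible field $v$ and a number $B<\infty$ such that
\[
\norm{\rho(t,\cdot)}_{H^{-1}}\leq B\exp\big(-C^{-1}\cK(\rho_0)^{-1/p}\,t\big)\quad\text{for all }t\geq0.
\]
At each time $v$ is compactly supported in $(0,1)^d$. Together with Theorem \ref{thm:lower} this gives
\begin{equation}\label{eq:main}
\gamma_p(\rho_0)\asymp\cK(\rho_0)^{-1/p}.
\end{equation}
\end{theorem}

Up to constants, the optimal rate therefore depends neither on the geometry nor on the regularity of $\rho_0$. The basic example is a dye filling a measurable set $A$ of volume $a\in(0,1/2]$. For it one computes $\cK(\mathbf 1_A-a)=k(a)$.

\begin{corollary}\label{cor:dye}
For such a set $\gamma_p(\mathbf 1_A-a)\asymp k(a)^{-1/p}$. In particular
\[
\gamma_2(\mathbf 1_A-a)\asymp\begin{cases}\sqrt{\log(1/a)},&d=2,\\ a^{-1/6},&d=3.\end{cases}
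\]
\end{corollary}

\begin{remark}
a) For data with values in $\{-1,0,1\}$ we obtain $\gamma_p\asymp\abs{\{\rho_0\neq0\}}^{-1/p}$, so \eqref{eq:IKX} is sharp for all of them. For a dilute dye \eqref{eq:IKX} only gives $a^{-1/p}$, which is too large by a power of $a$.

b) The decay need not slow down to a universal rate. For special data with small support one can see this by rescaling cellular flows such as those in \cite{ACM}. Corollary \ref{cor:dye} shows it even when the dye has to be spread over the whole torus.

c) Jensen's inequality gives $\cK(\rho_0)\leq k(\abs{\{\rho_0>0\}})$. Hence the heat kernel at a small time, minus its mean, is a real-analytic datum with a large optimal rate.
\end{remark}

\subsection{Uniformly regular fields}

The fields in Theorem \ref{thm:sharp} develop ever finer scales. The next statement shows that this is necessary in general.

\begin{proposition}\label{prop:regular}
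Let $v$ be admissible, and suppose that the functions $\nabla v(t,\cdot)$, $t\geq0$, have a common modulus of continuity. Then
\[
\limsup_{t\to\infty}\frac1t\log\frac1{\norm{\rho(t,\cdot)}_{H^{-1}}}\leq\Big(\frac{2}{\abs{\{\rho_0\neq0\}}}\Big)^{1/p}.
\]
\end{proposition}

This applies to all admissible fields that are steady, time-periodic, or uniformly bounded in $C^2$. Such fields mix a dye at rate at most $2^{1/p}$. As $a\to0$, they are slower than the optimum by an unbounded factor.

\subsection{Outline of the strategy}

If the mixing norm is small at time $T$, then most of the positive mass can be paired with nearby negative mass. These pairs were far apart initially, so the difference quotients of $v$ along them must have been large. The main estimate of Section \ref{sec:lower} is a weak $L^p$ bound for these quotients, with each pair weighted by \eqref{eq:c}. Its constant is independent of the pairing and of $\rho$.

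In Section \ref{sec:sharp} we first sort the datum into small cells. A typical cell contains two concentrated droplets in an almost constant background. We then bisect the cells again and again, each time splitting the droplets and carrying the pieces into the two halves. The cost of carrying a droplet is governed by its capacity. The ratio in which one droplet is split is a free parameter, which we use to give each half mean exactly zero. This handles rough data without additional cost.

The remaining cells have small total volume and are treated by a cruder device. It rests on an exchange lemma proved in Appendix \ref{sec:exchange}.

\subsection{Background and related results}

Exponential lower bounds for $p>1$ go back to Crippa and De Lellis \cite{CDL}. Versions for negative Sobolev norms are in \cite{IKX,Leger,Seis}. Our use of couplings and logarithmic distances follows \cite{BOS,Seis}. For $p=1$ the corresponding conjecture of Bressan \cite{Bressan} was recently disproved by Bou-Rabee and Cooperman \cite{BRC}. For time-periodic Sobolev fields, Bru\`e, Colombo and Johansson \cite{BCJ} bound the mixing rate in terms of Lyapunov exponents and $\norm{\rho_0}_{L^\infty}/\norm{\rho_0}_{L^2}$. Proposition \ref{prop:regular} is an elementary statement in the same spirit.

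Exponential decay was first achieved by Alberti, Crippa and Mazzucato \cite{ACM} for particular data. Yao and Zlato\v s \cite{YZ} achieved it for all bounded data in two dimensions, for a range of exponents that includes $p=2$. From \cite{YZ} we take the idea of balancing dyadic cells by the intermediate value theorem. Time-periodic and random mixers are constructed, for example, in \cite{BCG,ELM,EZ}. These works establish exponential decay, but do not identify the optimal rate of a given datum.

Two of our ingredients have precedents in the uniqueness theory for transport equations. The asymmetric Lusin--Lipschitz estimates of \cite{BCD}, see also \cite{CS}, exploit that the two points in a difference quotient may be distributed with different densities. Moving small blobs at small Sobolev cost is the mechanism behind the non-uniqueness examples in \cite{BCK,Kumar}.

Our starting point is \cite{Gebhard}. There the energy-constrained bound of \cite{LTD} is improved for one-dimensional data by taking the local proportion of the phases into account. That paper asks about general data and about Sobolev constraints. In our setting the proportion of the phases enters through the function $k$.

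\subsection{Further questions}

We do not determine the sharp constants in \eqref{eq:main}, even for two stripes of equal width. The construction uses that points have zero $p$-capacity, and we do not know the analogue of \eqref{eq:main} for $p>d$ and arbitrary measurable data. It would also be interesting to know how much of the gain in Corollary \ref{cor:dye} survives a small diffusivity.

\section{Improved lower bound}\label{sec:lower}

We write $\abs{x-y}$ for the distance on $\T^d$, and we identify functions on $\T^d$ with their periodic extensions. A coupling of two measures of equal mass is a measure on the product space that has them as marginals.

\subsection{The optimal pairing of concentrations}

Let $\pi_*$ be the image of Lebesgue measure on $(0,M)$ under the map $m\mapsto(q_+(m),q_-(M-m))$. It is a coupling of $\mu_+$ and $\mu_-$, and $\cK(\rho_0)=\int c\,d\pi_*$.

\begin{lemma}\label{lem:pairing}
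Every coupling $\pi$ of $\mu_+$ and $\mu_-$ satisfies $\int c\,d\pi\geq\cK(\rho_0)$.
\end{lemma}

\begin{proof}
The function $g(a)=k(\min\{a,1-a\})$ is concave and continuous on $[0,1]$ and vanishes at both endpoints. With the non-negative measure $\nu=-g''$ on $(0,1)$ we thus have $g(a)=\int\min\{(1-b)a,b(1-a)\}\,d\nu(b)$. Taking $a=\sigma/(s+\sigma)$ gives
\[
c(s,\sigma)=\int\min\Big\{\frac{1-b}{s},\frac b\sigma\Big\}\,d\nu(b)
=\int\!\!\int_0^\infty\mathbf 1_{\{s<(1-b)/z\}}\mathbf 1_{\{\sigma<b/z\}}\,dz\,d\nu(b).
\]
For all $s_0,\sigma_0>0$ we have
\[
\pi\big((0,s_0)\times(0,\sigma_0)\big)\geq\big(\mu_+((0,s_0))+\mu_-((0,\sigma_0))-M\big)^+,
\]
with equality for $\pi=\pi_*$. The claim follows by integration.
\end{proof}

\subsection{A capacitary estimate for difference quotients}

We use the following standard isocapacitary inequality, see \cite{Mazya}.

\begin{lemma}\label{lem:isocap}
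Let $f$ be Lipschitz on a cube $Q\subset\R^d$ of side $r$. Suppose that $f=0$ on a set of measure at least $\abs Q/2$, and that $f\geq1$ on $E\subset Q$. Then
\[
\abs Q\,k\big(\abs E/\abs Q\big)\leq Cr^p\int_Q\abs{\nabla f}^p\,dx.
\]
\end{lemma}

\begin{proof}
We may assume $r=1$ and $\abs E>0$. By Poincar\'e's inequality the mean of $f$ is at most $C\norm{\nabla f}_{L^p}$ in modulus. For $p<d$, Sobolev's inequality then gives $\abs E^{1/p-1/d}\leq C\norm{\nabla f}_{L^p}$. For $p=d$, Trudinger's inequality gives $\abs E\exp\big((C\norm{\nabla f}_{L^d})^{-d/(d-1)}\big)\leq C$. Both are the asserted bound.
\end{proof}

\begin{proposition}\label{prop:weak}
Let $\rho\in L^1(\T^d)$ have mean zero, and let $\pi$ be any coupling of $\rho^+dx$ and $\rho^-dy$. Set $w:=c(\abs{\rho(x)},\abs{\rho(y)})\,\pi$. Then for all $u\in C^\infty(\T^d;\R^d)$ and $\lambda>0$
\begin{equation}\label{eq:weak}
w\big(\{\abs{u(x)-u(y)}>\lambda\abs{x-y}\}\big)\leq C\lambda^{-p}\norm{\nabla u}_{L^p}^p.
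\end{equation}
Consequently, if $W$ is the total mass of $w$,
\begin{equation}\label{eq:strong}
\int\frac{\abs{u(x)-u(y)}}{\abs{x-y}}\,dw\leq CW^{1-1/p}\norm{\nabla u}_{L^p}.
\end{equation}
\end{proposition}

\begin{proof}
The left-hand side of \eqref{eq:weak} is also at most $W$. Since $p>1$, integrating the smaller of the two bounds in $\lambda$ gives \eqref{eq:strong}.

To prove \eqref{eq:weak} we may take $u$ scalar. By symmetry we may restrict $\pi$ and $w$ to the pairs with $\abs{\rho(x)}\geq\abs{\rho(y)}$. We will combine Lipschitz truncation \cite{AF} with Maz'ya's truncation at dyadic levels \cite{Mazya}.

\emph{Product sets:} Put $\nu=\pi/\abs{\rho(y)}$ and $\theta=\abs{\rho(y)}/\abs{\rho(x)}\in(0,1]$. Then $w\leq2k(\theta)\nu$. The second marginal of $\nu$ and the first marginal of $\theta\nu$ are both bounded by Lebesgue measure. In particular
\begin{equation}\label{eq:marginal}
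w(\T^d\times F)\leq2\abs F.
\end{equation}
Suppose that $\abs E,\abs F\leq V$ and $m:=\nu(E\times F)>0$. Then $m\leq V$ and $e:=\int_{E\times F}\theta\,d\nu\leq\abs E$. By Jensen's inequality and concavity,
\begin{equation}\label{eq:product}
w(E\times F)\leq2m\,k(e/m)\leq2Vk(e/V)\leq2Vk(\abs E/V).
\end{equation}
The final bound is trivial if $m=0$.

\emph{Lipschitz truncation:} Let $\cM$ be the uncentered maximal operator over axis-parallel cubes. Recall the pointwise estimate
\[
\abs{u(x)-u(y)}\leq C_0\abs{x-y}\big(\cM\abs{\nabla u}(x)+\cM\abs{\nabla u}(y)\big).
\]
Define
\[
G=\{\cM\abs{\nabla u}\leq\lambda/(4C_0)\},\qquad \Omega=G^c\cup\{\cM\mathbf 1_{G^c}>1/2\}.
\]
The maximal inequality gives $\abs\Omega\leq C\abs{G^c}\leq C\lambda^{-p}\norm{\nabla u}^p_{L^p}$. In view of \eqref{eq:marginal}, only pairs with $y\notin\Omega$ remain to be considered. We may thus assume $G\neq\emptyset$.

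Let $\tilde u$ be a $\lambda/2$-Lipschitz extension of $u|_G$ to $\T^d$, and set $g=2\abs{u-\tilde u}/\lambda$. The Lipschitz function $g$ vanishes on $G$, so
\begin{equation}\label{eq:g}
\norm{\nabla g}_{L^p}^p\leq C\lambda^{-p}\norm{\nabla u}_{L^p}^p+C\abs{G^c}\leq C\lambda^{-p}\norm{\nabla u}_{L^p}^p.
\end{equation}
If $y\notin\Omega$ and $\abs{u(x)-u(y)}>\lambda\abs{x-y}$, then $g(x)>\abs{x-y}$.

\emph{Dyadic levels:} For $j\in\Z$ let
\[
E_j=\{2^j<g\leq2^{j+1}\},\quad r_j=\min\{2^{j+1},1\},\quad f_j=\min\{(2^{1-j}g-1)^+,1\}.
\]
Then $f_j=1$ on $E_j$ and $f_j=0$ on $G$. Moreover $r_j\abs{\nabla f_j}\leq4\abs{\nabla g}\mathbf 1_{E_{j-1}}$ almost everywhere.

Consider a remaining pair $(x,y)$ with $x\in E_j$, and let $Q\subset[0,1]^d$ be the dyadic cube of side $r_j$ containing $x$. Then $y$ has a representative in the concentric cube $3Q$. Since $y\notin\Omega$, the set $G$ fills at least half of $3Q$. For every cube $Q$ with this property, \eqref{eq:product} and Lemma \ref{lem:isocap} yield
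\[
w\big((E_j\cap Q)\times3Q\big)\leq2\abs{3Q}\,k\Big(\frac{\abs{E_j\cap Q}}{\abs{3Q}}\Big)\leq C\int_{3Q\cap E_{j-1}}\abs{\nabla g}^p\,dx.
\]
For fixed $j$ the cubes $3Q$ cover $\T^d$ with multiplicity $3^d$, and the sets $E_{j-1}$ are disjoint. Summing over $Q$ and $j$ and using \eqref{eq:g} proves \eqref{eq:weak}.
\end{proof}

\subsection{Estimating the decay rate}

Let $X_t$ be the flow of $v$. Fix $T$ and put $\varepsilon=\norm{\rho(T,\cdot)}_{H^{-1}}>0$. Every $1$-Lipschitz function $\varphi$ satisfies $\int\rho(T,\cdot)\varphi\,dx\leq\varepsilon$. By Kantorovich duality, the positive and negative parts of $\rho(T,\cdot)$ therefore have a coupling with transport cost at most $\varepsilon$. Pulling it back, we obtain a coupling $\pi$ of $\rho_0^+dx$ and $\rho_0^-dy$ with
\[
\int\abs{X_T(x)-X_T(y)}\,d\pi\leq\varepsilon.
\]

For $r>0$ define the exceptional set
\[
Z_r=\{\abs{x-y}<r\}\cup\{\abs{X_T(x)-X_T(y)}>\varepsilon/r\}.
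\]
The second set has $\pi$-measure at most $r$. To estimate the first, fix $\eta>0$ and choose disjoint compact sets that carry all but $\eta$ of the masses of $\rho_0^+$ and $\rho_0^-$. Once $r$ is below their distance, the first set has $\pi$-measure at most $2\eta$. Thus $\pi(Z_r)\to0$ as $r\to0$, uniformly in $v$ and $T$.

For every $\xi>0$ we have
\[
\int_{Z_r}\Big(\frac1{\abs{\rho_0(x)}}+\frac1{\abs{\rho_0(y)}}\Big)d\pi\leq\abs{\{0<\abs{\rho_0}<\xi\}}+\frac2\xi\pi(Z_r).
\]
The left-hand side is therefore bounded by a number $\beta(r)$ that depends only on $\rho_0$ and $r$, and $\beta(r)\to0$ as $r\to0$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $w=c(\abs{\rho_0(x)},\abs{\rho_0(y)})\pi$. By Lemma \ref{lem:pairing}, its total mass $W$ is at least $\cK(\rho_0)$. Choose $r_0$ with $\beta(r_0)\leq\cK(\rho_0)/2$. Since $k\leq1$, we have $w(Z_{r_0})\leq W/2$. Every pair outside $Z_{r_0}$ satisfies
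\[
\log\frac{r_0^2}{\varepsilon}\leq\int_0^T\frac{\abs{v(t,X_t(x))-v(t,X_t(y))}}{\abs{X_t(x)-X_t(y)}}\,dt.
\]

The image of $\pi$ under $X_t\times X_t$ couples the positive and negative parts of $\rho(t,\cdot)$. As $\rho$ is constant along trajectories, the corresponding weighted measure is the image of $w$. Integrating the last inequality against $w$ and applying \eqref{eq:strong} at each time, we find
\[
\frac W2\log\frac{r_0^2}\varepsilon\leq CW^{1-1/p}\int_0^T\norm{\nabla v(t,\cdot)}_{L^p}\,dt.
\]
The theorem follows from $W\geq\cK(\rho_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
After a change of sign we may assume $V:=\abs{\{\rho_0<0\}}\geq\frac12\abs{\{\rho_0\neq0\}}$. Let $\omega$ be the common modulus of continuity. For $(x,y)\notin Z_r$, differentiating $\log\min\{\abs{X_t(x)-X_t(y)},r\}$ gives
\[
\log\frac{r^2}\varepsilon\leq\int_0^T\big(\abs{\nabla v(t,X_t(y))}+\omega(r)\big)\,dt.
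\]
The second marginal of $\pi/\abs{\rho_0(y)}$ is Lebesgue measure on $\{\rho_0<0\}$. Integrating against this measure and using H\"older's inequality, we obtain for small $r$
\[
(V-\beta(r))\log\frac{r^2}{\varepsilon}\leq T\big(V^{1-1/p}+V\omega(r)\big).
\]
Divide by $T$, let $T\to\infty$, and then let $r\to0$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

All boxes below are axis-parallel. A \emph{stirring} of a box $Q$ is a divergence-free field $u$ on $[0,1]\times\R^d$ with spatial support in a compact subset of the interior of $Q$. We require it to be smooth apart from finitely many jumps in time. Its \emph{cost} is $\sup_t\norm{\nabla u(t,\cdot)}_{L^p}$. If $\Phi$ is its time-one map, we say that it transforms $f$ into $f\circ\Phi^{-1}$. We will use three elementary rules.
\begin{itemize}
\item If stirrings are performed one after another, during times proportional to their costs, then the costs add. Reversing a stirring or stopping it early does not increase its cost.
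\item Simultaneous stirrings of disjoint boxes, with costs $K_i$, have total cost at most $(\sum K_i^p)^{1/p}$.
\item Conjugation by an affine map with linear part $A$ multiplies the cost by at most $\norm A\norm{A^{-1}}\abs{\det A}^{1/p}$.
\end{itemize}

We also need to localize divergence-free fields $U$ that are constant ($n=0$) or linear ($n=1$). For a cutoff function $\chi$, the field
\begin{equation}\label{eq:cutoff}
U^\chi_i:=\frac1{d-1+n}\sum_j\partial_j\big(\chi\,(U_ix_j-U_jx_i)\big)
\end{equation}
is divergence-free and equals $U$ on every open set where $\chi=1$.

Let $Q^-$ and $Q^+$ denote the halves of the unit cube $Q$ in direction $x_1$. The following lemma is proved in Appendix \ref{sec:exchange}.

\begin{lemma}\label{lem:exchange}
For every $\varepsilon>0$ there is a stirring of the unit cube with $\abs{\Phi(Q^-)\triangle Q^+}<\varepsilon$ and with cost at most $C$, independently of $\varepsilon$.
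\end{lemma}

By conjugation, two congruent boxes with a common face can be exchanged up to an arbitrarily small error, while everything else stays at rest. The same holds for any two tiles of a cubical grid. Indeed, their transposition is a product of exchanges of neighbors along a path joining them, and this product restores the intermediate tiles.

\begin{lemma}\label{lem:balance}
Let $f\in L^1(Q)$ have mean zero on the unit cube $Q$. Then a stirring of cost at most $C$ transforms $f$ into a function with mean zero on both $Q^-$ and $Q^+$.
\end{lemma}

\begin{proof}
Suppose $I:=\int_{Q^+}f\neq0$. Along the stirring of Lemma \ref{lem:exchange} the integral over $Q^+$ varies continuously. For small $\varepsilon$ its final value is close to $-I$. Stop when it vanishes.
\end{proof}

\subsection{Step 1: Splitting droplets}

\begin{lemma}\label{lem:translate}
Let $0<r\leq h\leq1$. A ball of radius $r$ can be translated by any vector of length at most $h$, using a field supported in the concentric ball of radius $3h$, at cost at most $C(h\,k(r^d))^{1/p}$.
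\end{lemma}

\begin{proof}
Let $U$ be the translation vector. Take $\chi$ supported in $\overline{B}_{2h}$ and equal to $1$ on $B_r$, and use the field $U^\chi(x-tU)$. We have
\[
\abs{\nabla U^\chi}\leq Ch\big(\abs{\nabla\chi}+\abs x\abs{\nabla^2\chi}\big).
\]
If $p<d$, let $\chi$ be a standard cutoff between the radii $r$ and $2r$. Then $\norm{\nabla U^\chi}^p_{L^p}\leq Ch^pr^{d-p}\leq Ch\,k(r^d)$.

If $p=d$, let $\chi$ be a fixed smooth step function of $\log(\abs x/r)/\log(2h/r)$. Then
\[
\norm{\nabla U^\chi}^d_{L^d}\leq Ch^d\big(1+\log(h/r)\big)^{1-d}\leq Ch\,k(r^d),
\]
because $1+\log(1/r)\leq(1+\log(h/r))(1+\log(1/h))\leq h^{-1}(1+\log(h/r))$.
\end{proof}

In the unit cube $Q$, let $D(Q,\alpha)$ and $D'(Q,\alpha)$ be the cubes of volume $\alpha$ centered at $(\frac13,\dots,\frac13)$ and $(\frac23,\dots,\frac23)$, respectively. In any other box we define these \emph{droplets} by rescaling the coordinates. Thus $\alpha$ is always the volume fraction of the droplet in its box.

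\begin{lemma}\label{lem:split}
There is $a_*=a_*(d)>0$ with the following property. Let $\alpha,\alpha'\in(0,2a_*]$ and $\varepsilon>0$. Then there are stirrings of the unit cube, indexed by $\tau\in[\frac14,\frac34]$ and of cost at most $Ck(\max\{\alpha,\alpha'\})^{1/p}$, whose time-one maps $\Phi_\tau(x)$ are continuous in $(\tau,x)$ and satisfy
\begin{gather*}
\abs{\Phi_\tau(D(Q,\alpha))\,\triangle\,\big(D(Q^-,2\tau\alpha)\cup D(Q^+,2(1-\tau)\alpha)\big)}<\varepsilon,\\
\abs{\Phi_\tau(D'(Q,\alpha'))\,\triangle\,\big(D'(Q^-,\alpha')\cup D'(Q^+,\alpha')\big)}<\varepsilon.
\end{gather*}
\end{lemma}

\begin{proof}
The centers of the two initial and the four final droplets are six distinct interior points of $Q$. We treat $D(Q,\alpha)$ by a stirring that avoids fixed neighborhoods of the three primed centers. Afterwards $D'(Q,\alpha')$ is treated in the same way with $\tau=\frac12$, avoiding the unprimed centers. For small $a_*$ the two procedures do not interfere.

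Let $z$ be the center of $D(Q,\alpha)$, and put $\ell=\alpha^{1/d}$ and $r=\sqrt d\,\ell$. By concavity, $\alpha+k(r^d)\leq Ck(\alpha)$.

\emph{Cutting:} Divide the droplet orthogonally to $e_1$ into boxes $A_1$ and $A_2$ of volumes $\tau\alpha$ and $(1-\tau)\alpha$. Move $A_1$ to $A_1+10d\ell e_2$ by $10d$ successive exchanges with neighboring boxes. This leaves $A_2$ at rest and costs at most $C\alpha^{1/p}$. We use affine conjugates of a single stirring from Lemma \ref{lem:exchange}. The maps are then continuous in $\tau$, and the error can be made smaller than $\varepsilon$ for all $\tau$. The remaining steps introduce no further error.

\emph{Carrying:} The two boxes now lie in $B_r(z+ye_2)$ and $B_r(z)$, where $y=10d\ell\geq10r$. Translate the first ball by $he_2$, using Lemma \ref{lem:translate} with $h=y/5$. This does not affect the second ball and replaces $y$ by $6y/5$. Repeat until $y$ exceeds a small dimensional constant. The costs form a geometric series with sum at most $Ck(\alpha)^{1/p}$.

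A bounded number of further translations, with a fixed small $h$, takes first one ball and then the other to its final center. Since $d\geq2$, the paths can be chosen to avoid the other centers. None of these translations depends on $\tau$.

\emph{Reshaping:} Each box now lies within distance $r$ of its final center. It has the required volume, and its sides are comparable to $\ell$. A translation followed by the flow of a trace-free diagonal linear field maps it onto the final droplet. Localize both fields by \eqref{eq:cutoff} to a ball of radius $Cr$. Their gradients are bounded by $C$, so the cost is at most $C\alpha^{1/p}$. They depend continuously on $\tau$.
\end{proof}

\subsection{Step 2: Preparing the datum}

Bisect $[0,1]^d$ repeatedly, using the directions $x_1,\dots,x_d$ in cyclic order. The boxes obtained after $m$ bisections are the \emph{cells of generation $m$}. Their aspect ratio is at most $2$, and their diameter is at most $C2^{-m/d}$. They are cubes when $d$ divides $m$. A function is \emph{balanced at generation $m$} if it has mean zero on each of these cells.

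\begin{lemma}\label{lem:reach}
Let $d$ divide $m$, and let $g$ have the same distribution as $\rho_0$. Suppose that $g$ is balanced at generation $m$ and does not vanish almost everywhere on any cell of this generation. Then stirrings of $[0,1]^d$ transform $\rho_0$ into functions that are balanced at generation $m$ and arbitrarily close to $g$ in $L^1$.
\end{lemma}

\begin{proof}
Without the balance condition this is a classical approximation argument, compare \cite{BG}. Let $\bar\rho$ and $\bar g$ be the averages of $\rho_0$ and $g$ over the tiles of a fine dyadic grid. Permute the tiles so that the values of $\bar\rho$ are ordered like those of $\bar g$. Monotone rearrangement is an $L^1$ contraction, so the resulting distance is at most $\norm{\bar\rho-\rho_0}_{L^1}+\norm{g-\bar g}_{L^1}$. Lemma \ref{lem:exchange} realizes the permutation up to an arbitrarily small error. Hence there are stirred versions $f_j$ of $\rho_0$ with $f_j\to g$ in $L^1$.

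Enumerate the cells as $Q_1,\dots,Q_N$ so that consecutive ones share a face. Let $i<N$, and assume that all $f_j$ have mean zero on $Q_1,\dots,Q_{i-1}$. For every small dyadic $h$, both $Q_i$ and $Q_{i+1}$ contain tiles of side $h$ on which $g$ has positive mean, and tiles on which it has negative mean. A sufficiently accurate exchange of a positive tile of $Q_i$ with a negative tile of $Q_{i+1}$ makes the integral of $g$ over $Q_i$ negative. An exchange with the opposite signs makes it positive. Both stirrings can be supported in a set $U\subset Q_i\cup Q_{i+1}$ with $\abs U\leq Ch^{d-1}$.

For large $j$ these two stirrings produce the same signs when applied to $f_j$. Stopping one of them at a suitable time therefore gives mean zero on $Q_i$. This changes $f_j$ by at most $2\int_U\abs{f_j}$ in $L^1$ and leaves the earlier cells untouched. Letting first $j\to\infty$ and then $h\to0$, we obtain a new sequence converging to $g$, with mean zero on $Q_1,\dots,Q_i$. After $N-1$ steps the mean on the last cell vanishes automatically.
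\end{proof}

A \emph{type} is a tuple $(a,a',s,s',b)$ of real numbers with
\[
a,a'\in(0,a_*],\qquad as+a's'+(1-a-a')b=0.
\]
For a cell $Q$ of this type and $\alpha\in(0,2a_*]$ we define on $Q$ the pattern
\[
P_{Q,\alpha}:=b+(s-b)\mathbf 1_{D(Q,\alpha)}+(s'-b)\mathbf 1_{D'(Q,a')}.
\]
It satisfies
\begin{equation}\label{eq:mean}
\int_QP_{Q,\alpha}\,dx=(\alpha-a)(s-b)\abs Q.
\end{equation}
The size of the first droplet will be our control parameter. The second droplet allows the background value $b=0$.

\begin{proposition}\label{prop:prepare}
There is $\delta>0$, depending on $\rho_0$, with the following property. For every $\eta>0$ there are a stirred version $f$ of $\rho_0$, a generation $m_0$, and a family $\cG$ of cells of that generation with types $(a_Q,a'_Q,s_Q,s'_Q,b_Q)$, such that
\begin{enumerate}[(i)]
\item $f$ is balanced at generation $m_0$,
\item every $Q\in\cG$ satisfies $a_Q\abs{s_Q-b_Q}\geq\delta$ and $\int_Q\abs{f-P_{Q,a_Q}}\leq\eta\abs Q$,
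\item summing over the cells of generation $m_0$,
\[
\sum_{Q\in\cG}\abs Q\,k(\max\{a_Q,a_Q'\})+\sum_{Q\notin\cG}\abs Q\leq C\cK(\rho_0).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cK=\cK(\rho_0)$ and $z=\abs{\{\rho_0=0\}}$, and let $\delta_\xi$ denote the Dirac mass at $\xi$. The distribution of $\rho_0$ is the probability measure
\[
\lambda=z\delta_0+\int\big(s^{-1}\delta_s+\sigma^{-1}\delta_{-\sigma}\big)\,d\pi_*(s,\sigma).
\]

\emph{Decomposition of $\lambda$:} Choose $R>1$ so large that the square $S=[1/R,R]^2$ satisfies
\[
V:=\int_S\big(s^{-1}+\sigma^{-1}\big)\,d\pi_*>0,\qquad\int_{S^c}\big(s^{-1}+\sigma^{-1}\big)\,d\pi_*\leq\cK.
\]
If $z>0$, choose $\zeta\in(0,a_*z]$ with $k(\zeta/z)\leq\cK$. If $z=0$, set $\zeta=0$. These choices do not depend on $\eta$, and we may assume $\eta\leq1/R$.

Partition $S$, up to a $\pi_*$-null set, into finitely many sets $S_i$ of positive measure and diameter at most $\eta/2$. Let
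\[
\lambda_i=\int_{S_i}\big(s^{-1}\delta_s+\sigma^{-1}\delta_{-\sigma}\big)\,d\pi_*.
\]
This measure has first moment zero. Denote its mass by $V_i$. Its restrictions $\lambda_i^\pm$ to the two half-lines each have mass at least $V_i/(1+R^2)$. Write the smaller of these masses as $\theta_iV_i$. On $S_i$ the fractions $s/(s+\sigma)$ and $\sigma/(s+\sigma)$ vary by a factor of at most $4$. By concavity of $k$ it follows that
\begin{equation}\label{eq:sum}
\sum_iV_ik(\theta_i)\leq4\cK.
\end{equation}

We now select the following \emph{pieces} of $\lambda$:
\begin{gather*}
(1-\zeta)\lambda_i\quad\text{for those $i$ with }\theta_i\leq a_*,\\
\zeta\lambda_i+z\frac{V_i}V\delta_0\quad\text{for all $i$, provided }z>0.
\end{gather*}
Each piece has first moment zero, and their sum is at most $\lambda$. By \eqref{eq:sum}, the part of $\lambda$ that they do not cover has mass at most $\cK+4\cK/k(a_*)$.

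\emph{The types:} After normalization, each piece has the form
\[
a\nu+a'\nu'+(1-a-a')\nu''
\]
with probability measures $\nu,\nu',\nu''$, each supported in an interval of length $\eta/2$. For a piece of the first kind, let $\nu=\nu'$ be the normalization of the lighter of the measures $\lambda_i^\pm$, and $\nu''$ that of the heavier one. Here $a=a'=\theta_i/2$. For a piece of the second kind, let $\nu,\nu'$ be the normalizations of $\lambda_i^+,\lambda_i^-$, and let $\nu''=\delta_0$. Here
\[
\frac{\zeta V}{1+R^2}\leq a,a'\leq\frac\zeta z.
\]

Let $s,s',b$ be the means of $\nu,\nu',\nu''$. Then $(a,a',s,s',b)$ is a type with $\abs{s-b}\geq1/R$. In both cases $a\abs{s-b}$ has a positive lower bound $\delta$ that is independent of $\eta$. By \eqref{eq:sum} and the choice of $\zeta$, the masses of the pieces, weighted by $k(\max\{a,a'\})$, add up to at most $5\cK$.

\emph{Arrangement in cells:} Let $m_0$ be a large multiple of $d$. To a piece of mass $\omega$ assign $\lfloor2^{m_0}\omega\rfloor-1$ cells of generation $m_0$, and give them its type. The assigned cells form $\cG$. On such a cell $Q$, define $g$ so that its normalized distributions on $D(Q,a)$, on $D'(Q,a')$ and on the rest of $Q$ are $\nu$, $\nu'$ and $\nu''$. Then $\abs{g-P_{Q,a}}\leq\eta/2$ on $Q$.

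The unused part of $\lambda$ has first moment zero, and its mass equals the volume of the remaining cells. This volume is at most $C\cK$ for large $m_0$, which gives (iii). The unused part also dominates a positive multiple of $\lambda$, so it is not concentrated at zero. On each remaining cell, let the normalized distribution of $g$ be the normalization of this unused part.

The function $g$ satisfies the assumptions of Lemma \ref{lem:reach}. A sufficiently close approximation $f$ from that lemma has properties (i) and (ii).
\end{proof}

\subsection{Step 3: The iteration}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write again $\cK=\cK(\rho_0)\leq1$, and apply Proposition \ref{prop:prepare} with $\eta=\delta\cK/30$. For $m\geq m_0$ we construct a stirred version $f_m$ of $\rho_0$ that is balanced at generation $m$, together with a family $\cG_m$ of cells of that generation. Each $Q\in\cG_m$ inherits the type of an ancestor in $\cG$. It also carries a number $\alpha_Q\in(0,2a_*]$ such that
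\begin{equation}\label{eq:good}
e(Q):=\int_Q\abs{f_m-P_{Q,\alpha_Q}}\,dx\leq\frac\delta{10}\abs Q.
\end{equation}
We start with $f_{m_0}=f$, $\cG_{m_0}=\cG$ and $\alpha_Q=a_Q$. To pass from $m$ to $m+1$ we stir all cells simultaneously. Let $Q^\pm$ denote the two children of a cell $Q$.

\emph{Cells outside $\cG_m$:} Lemma \ref{lem:balance} gives both children mean zero, at cost at most $C\abs Q^{1/p}$. These children are not included in $\cG_{m+1}$.

\emph{Cells in $\cG_m$:} We drop the index $Q$. Since $f_m$ has mean zero on $Q$, \eqref{eq:mean} and \eqref{eq:good} imply $\abs{\alpha-a}\abs{s-b}\leq\delta/10$. Hence
\[
0.9\,a\leq\alpha\leq1.1\,a.
\]
Transplant Lemma \ref{lem:split} to $Q$, with the fractions $\alpha$ and $a'$. Let $P_\tau$ be the function equal to $P_{Q^-,2\tau\alpha}$ on $Q^-$ and to $P_{Q^+,2(1-\tau)\alpha}$ on $Q^+$. Both new fractions are at most $1.65\,a\leq2a_*$. Choose the accuracy in the lemma so that for all $\tau$
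\[
\int_Q\abs{P_{Q,\alpha}\circ\Phi_\tau^{-1}-P_\tau}\,dx\leq2^{-m}\eta\abs Q.
\]
As $\Phi_\tau$ preserves volume, it follows that
\begin{equation}\label{eq:error}
\int_Q\abs{f_m\circ\Phi_\tau^{-1}-P_\tau}\,dx\leq e(Q)+2^{-m}\eta\abs Q\leq0.15\,\delta\abs Q.
\end{equation}

By \eqref{eq:mean},
\[
\int_{Q^-}P_\tau\,dx=\Big(\tau\alpha-\frac a2\Big)(s-b)\abs Q.
\]
The first factor is at most $-0.225\,a$ for $\tau=\frac14$ and at least $0.175\,a$ for $\tau=\frac34$. Since $a\abs{s-b}\geq\delta$, estimate \eqref{eq:error} shows that $\int_{Q^-}f_m\circ\Phi_\tau^{-1}\,dx$ has opposite signs at these two values of $\tau$. This integral is continuous in $\tau$, and we use a value at which it vanishes. Both children then have mean zero.

Set $\alpha_{Q^-}=2\tau\alpha$ and $\alpha_{Q^+}=2(1-\tau)\alpha$. A child is included in $\cG_{m+1}$ if it satisfies \eqref{eq:good} for $f_{m+1}$. Otherwise we call it \emph{discarded}.

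\emph{The cost:} Let $E_m=\sum_{Q\in\cG_m}e(Q)$, and let $V_m$ be the volume discarded in the step from $m$ to $m+1$. By \eqref{eq:error},
\[
E_{m+1}+\frac\delta{10}V_m\leq E_m+2^{-m}\eta.
\]
Since $E_{m_0}\leq\eta$, we obtain $\sum_mV_m\leq30\eta/\delta=\cK$. Together with Proposition \ref{prop:prepare} (iii), this bounds the $p$-th power of the cost of every step by
\[
C\sum_{Q\in\cG_m}\abs Q\,k(\max\{a_Q,a_Q'\})+C\sum_{Q\notin\cG_m}\abs Q\leq C\cK.
\]

\emph{Conclusion:} Each step can thus be performed in a time $T_0=C\cK^{1/p}$ with $\norm{\nabla v}_{L^p}\leq\frac12$. Under the same bound the preparation takes some finite time $t_0$. The concatenated field has finitely many jumps on each bounded time interval. Between consecutive jumps we reparametrize time smoothly, with a speed that is at most $2$ and vanishes near the endpoints. The resulting field is smooth and admissible.

For $t\geq t_0+(m-m_0)T_0$ the solution is balanced at generation $m$, because all later stirrings preserve the cells of that generation. Poincar\'e's inequality on these cells gives
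\[
\norm{\rho(t,\cdot)}_{H^{-1}}\leq C2^{-m/d}\norm{\rho_0}_{L^2}.
\]
This is exponential decay at the rate $\log2/(dT_0)$.
\end{proof}

\appendix

\section{Exchanging the halves of a cube}\label{sec:exchange}

We reduce one exchange to finitely many smooth motions and to exchanges of much smaller boxes. The small boxes have little total volume, which gives a contracting recursion for the cost.

\begin{proof}[Proof of Lemma \ref{lem:exchange}]
Center the cube $Q$ at the origin, so that $Q^-=Q\cap\{x_1<0\}$. Color $Q^-$ red and $Q^+$ blue. Let $\Lambda(\varepsilon)\in[0,\infty]$ be the infimum of the costs of all stirrings with $\abs{\Phi(Q^-)\triangle Q^+}\leq\varepsilon$. This function is non-increasing, and $\Lambda(1)=0$.

Fix an integer $N=N(d)>16$ with $(N/4-4)^d\geq2dN^{d-1}$. We claim that whenever $1/h$ is a multiple of $2N$,
\begin{equation}\label{eq:recursion}
\Lambda(C_1h\varepsilon)\leq C_h+C_1h^{1/p}\Lambda(\varepsilon).
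\end{equation}
Here $C_1$ depends only on $d$ and $p$, and $C_h<\infty$ is independent of $\varepsilon$. Once \eqref{eq:recursion} is known, fix $h$ with $C_1h^{1/p}\leq\frac12$. Then $\Lambda(\varepsilon/2)\leq C_h+\frac12\Lambda(\varepsilon)$. Hence $\Lambda(2^{-j})\leq2C_h$ for all $j$, which proves the lemma.

To prove \eqref{eq:recursion}, divide $Q$ into tiles of side $h$, indexed by integer vectors. Let $\cL$ be the set of tiles in $Q^-$ that touch $\partial Q^-$, so that $\#\cL\leq2dh^{1-d}$. Let $\cS$ be the set of tiles in $Q^-$ that have distance at least $5h$ from $\partial Q^-$ and whose indices are all divisible by $4$. We use two kinds of moves.

\emph{Local moves:} Such a move exchanges at most $2dh^{1-d}$ disjoint pairs of tiles, with partners at distance at most $Ch$. Each transposition is a product of at most $C$ exchanges of neighbors along a shortest path, and each path meets at most $C$ others. The move can therefore be performed in $C$ rounds. Each round consists of at most $2dh^{1-d}$ simultaneous exchanges on disjoint boxes of volume $2h^d$. If we use rescaled stirrings with error $\varepsilon$ and cost at most $\Lambda(\varepsilon)+1$, the move has error at most $Ch\varepsilon$ and cost at most $Ch^{1/p}(\Lambda(\varepsilon)+1)$.

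\emph{Sparse moves:} Suppose that the blue part of $Q^-$ consists of tiles from $\cS$. Then any blue tile of $\cS$ can be moved to the position of any red tile of $\cS$, as follows. Translate it by $2h(e_1+e_2)$. Then move it along coordinate directions to its target shifted by the same vector, and finally undo the shift.

On the middle part of this path, one of its first two indices always equals $2$ modulo $4$. Along the whole path the tile thus keeps distance at least $h$ from the other blue tiles, and at least $3h$ from $\partial Q^-$. Localize the translations by \eqref{eq:cutoff} to the $h/2$-neighborhood of the moving tile. All other fluid that is set in motion is red, so the move has no error. In this way the blue tiles can be transferred to any subset of $\cS$ of the same cardinality, at a cost bounded in terms of $h$.

\emph{Detaching the red set:} Divide $Q^-$ into cubical blocks of side $Nh$. Each block contains at most $2dN^{d-1}$ tiles of $\cL$ and at least $(N/4-4)^d$ tiles of $\cS$. We can therefore match $\cL$ with a set $\cS_2\subset\cS$ so that partners lie in the same block. The $(Nh)^{1-d}$ blocks adjacent to $\{x_1=0\}$ contain at least $2dh^{1-d}$ tiles of $\cS$. Choose among these a set $\cS_1$ with $\#\cS_1=\#\cL$.

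Now exchange the tiles of $\cS_1$ with their mirror images in $Q^+$, by a local move. Transfer the blue tiles from $\cS_1$ to $\cS_2$ by sparse moves. Then exchange $\cS_2$ with $\cL$, by a second local move. Up to an error $Ch\varepsilon$, the red set is now a union of tiles $A$ that has distance at least $h$ from $\partial Q$ and from $\{x_1=0\}$.

\emph{A half turn:} Let $J(x)=(-x_1,-x_2,x_3,\dots,x_d)$. Choose a norm $n(x_1,x_2)$ that is smooth away from zero, whose closed unit ball lies in $(-\frac12,\frac12)^2$, and which satisfies $n<1$ on $[-\frac12+h,\frac12-h]^2$. The function $n^2$ is homogeneous of degree two, so all non-constant orbits of $\nabla^\perp n^2$ have the same period. Since $n^2$ is even, the flow after half a period is $J$.

Multiply this field by a cutoff of the form $\chi_1(n)\chi_2(x_3,\dots,x_d)$ that equals $1$ on $A$ and vanishes near $\{n=0\}$ and near $\partial Q$. The cutoff is constant along orbits, so the resulting field is smooth and divergence-free. It moves $A$ exactly onto $J(A)$, at a cost bounded in terms of $h$.

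Finally, the detaching procedure conjugated by $J$ takes $Q^+$ to $J(A)$, up to an error $Ch\varepsilon$. Run it backwards. Altogether we have moved $Q^-$ to $Q^+$ by four local moves and by error-free motions whose cost is independent of $\varepsilon$. This proves \eqref{eq:recursion}.
\end{proof}

\end{document}
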